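\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Spectral rigidity of the harmonic oscillator\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the line, the harmonic oscillator has an infinite dimensional family of
isospectral perturbations by Schwartz potentials. We prove that in every
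dimension $n\geq2$ it has no isospectral perturbation by a short-range
potential. For $n\geq 3$, no non-constant potential of this type even leaves
the time evolution periodic. Up to a change of coordinates, the same holds when
the metric is perturbed as well, provided that the metric is even or that the
spectrum is known for two positions of the harmonic trap. We assume neither
smallness nor nontrapping. We also prove a Borg type theorem for potentials
with no prescribed asymptotics: the eigenvalues together with their parities
characterize the harmonic oscillator.
\end{abstract}

\section{Introduction}

We ask whether the operator
\[
H=-\frac12\sum_{j,k=1}^n\pa_{x_j}a_{jk}(x)\pa_{x_k}+\frac12|x|^2+V(x)
\]
on $L^2(\R^n)$ can have the same eigenvalues as the harmonic oscillator
\[
H_0=-\frac12\triangle+\frac12|x|^2 .
\]
We begin with the short-range perturbations introduced by Mao and
Nakamura~\cite{MN}. Let $S^m$ be the class of smooth functions on $\R^n$ with
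$|\pa^\alpha f(x)|\leq C_\alpha\jap{x}^{m-|\alpha|}$ for all $\alpha$.

\begin{ass}
The functions $a_{jk}$ and $V$ are real, and the matrix $(a_{jk}(x))$ is
symmetric and positive definite at every point. For some $\mu>1$,
\[
a_{jk}-\delta_{jk}\in S^{-\mu},\qquad V\in S^{2-\mu}.
\]
\end{ass}

Without loss of generality we take $\mu<2$. The potential $V$ may grow almost
linearly. The operator $H$ is essentially self-adjoint on $C_0^\infty(\R^n)$
and has discrete spectrum. The eigenvalues of $H_0$ are $E_j=j+n/2$, $j\geq0$,
with multiplicities $d_j=\binom{j+n-1}{n-1}$. An operator is
\emph{isospectral} to $H_0$ if it has these eigenvalues and multiplicities. We
call $H$ \emph{periodic} if $e^{-2\pi iH}$ is a scalar, that is, if its
spectrum lies in a translate of $\Z$.

Changes of coordinates give trivial examples. We call a diffeomorphism $\Psi$
of $\R^n$ \emph{admissible} if $\Psi(x)-x\in S^{1-\mu}$, and we set
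$T_\Psi u=|\det\Psi'|^{1/2}\,u\circ\Psi$. Then $T_\Psi H_0T_\Psi^{-1}$
satisfies Assumption~A and is isospectral to $H_0$. Our first result is a
converse.

\begin{thm}\label{thm:main}
Let $n\geq2$. Suppose Assumption~A and one of the following conditions:
\begin{itemize}
\item[(a)] $a_{jk}(-x)=a_{jk}(x)$ for all $j,k$ and $x$;
\item[(b)] $H+F\cdot x$ is periodic for some $F\in\R^n\setminus\{0\}$.
\end{itemize}
(i) If $H$ is isospectral to $H_0$, then $H=T_\Psi H_0T_\Psi^{-1}$ with an
admissible $\Psi$.\newline
(ii) If $n\geq3$ and $H$ is periodic, then $H=T_\Psi H_0T_\Psi^{-1}+c$ with an
admissible $\Psi$ and a constant $c$.

In particular, $H_0+V$ is isospectral to $H_0$ only if $V=0$. For $n\geq3$ it
is periodic only if $V$ is constant.
\end{thm}

No symmetry of $V$ is required. Adding $F\cdot x+|F|^2/2$ to $H$ moves the
center of the trap to $-F$. So case (b) shows that two spectra characterize
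$H_0$, up to coordinates, among all operators satisfying Assumption~A.

\begin{rem}\label{rem:MT}
The theorem is false for $n=1$. McKean and Trubowitz~\cite{MT} constructed an
infinite dimensional family of Schwartz functions $v$ on $\R$ such that $H_0+v$
is isospectral to $H_0$. An example is
\[
v(x)=-\frac{d^2}{dx^2}\log\Bigl(1+\int_x^\infty e^{-y^2}dy\Bigr).
\]
For $n\geq2$, the potential $V(x)=v(x_1)$ is isospectral, and it is bounded
with all its derivatives. Thus the decay of the derivatives in Assumption~A
cannot be dropped.
\end{rem}

The conclusion about the coefficients $a_{jk}$ needs only the periodicity of
singularities. Let $g=(a_{jk})^{-1}$, regarded as a Riemannian metric, and let
$g_0$ be the Euclidean metric. We write
\[
k(x,\xi)=\frac12\sum_{i,j}a_{ij}(x)\xi_i\xi_j,\qquad
k_0(x,\xi)=\frac12|\xi|^2,\qquad \Gamma(x,\xi)=(-x,-\xi).
\]
Let $\T_\pm$ be the set of points of
$\R^{2n}\setminus0=\{(x,\xi):\xi\neq0\}$ whose geodesic tends to infinity as
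$t\to\pm\infty$. We define
\[
S_\pm=\lim_{t\to\pm\infty}\exp(-tH_{k_0})\circ\exp(tH_k)\quad\text{on }\T_\pm,
\qquad \sigma=S_+\circ S_-^{-1}.
\]
The \emph{scattering map} $\sigma$ has domain $S_-(\T_+\cap\T_-)$. We say that
\emph{singularities recur} for $H$ if $\WF(e^{-2\pi iH}u)=\WF(u)$ for every
$u\in L^2(\R^n)$.

\begin{thm}\label{thm:sing}
Let $n\geq2$, and suppose Assumption~A.\newline
(i) Singularities recur for $H$ if and only if
$\T_+=\T_-=\R^{2n}\setminus0$ and $(\Gamma\sigma)^2=\id$.\newline
(ii) Suppose singularities recur for $H$. Suppose also that $g$ is even, or
that singularities recur for $H+F\cdot x$ with some $F\neq0$. Then
$g=\Psi^*g_0$ with an admissible $\Psi$.
\end{thm}

Our last result concerns $-\frac12\triangle+U$, where $U$ is not assumed to
resemble $\frac12|x|^2$ at infinity. The next condition says that $U$ varies
slowly on the scale of the local wavelength.

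\begin{ass}
The function $U$ is real, smooth, bounded below, and of at most polynomial
growth. With $\Lambda(x)=1+|x|^2+U(x)-\inf U$, there is $\kappa\in[0,\frac12)$
such that
\[
|\pa^\alpha U(x)|\leq C_\alpha\Lambda(x)^{1+\kappa|\alpha|}
\quad\text{for all }\alpha .
\]
\end{ass}

For instance, it holds if $U$ is bounded below and
$\pa^\alpha U=O(\jap{x}^{2+\varrho|\alpha|})$ for all $\alpha$, with some
$\varrho<1$.

\begin{thm}\label{thm:borg}
Let $n\geq1$, and let $U$ satisfy Assumption~B. Suppose $-\frac12\triangle+U$
is isospectral to $H_0$, and that its eigenprojections $P_j$ satisfy
\begin{equation}\label{eq:dipole}
P_jx_aP_j=0\qquad\text{for all $j\geq0$ and $a=1,\dots,n$.}
\end{equation}
Then $U(x)=\frac12|x|^2$. In particular, this conclusion holds if $U$ is even
and the spectra on even functions and on odd functions agree with those of
$H_0$.
\end{thm}

\begin{rem}
Condition \eqref{eq:dipole} says that there is no linear Stark effect. By
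Remark~\ref{rem:MT} it cannot be omitted in any dimension. For an even
isospectral $U$ it is automatic if $n=1$. It is also automatic if
$\sup|U-\frac12|x|^2|<1$, by the min-max principle in each parity class.
\end{rem}

Recurrence of singularities for potential perturbations of $H_0$ goes back to
Zelditch~\cite{Ze1}; see Doi~\cite{Do} for larger potentials and
Wunsch~\cite{Wu} for scattering metrics. Mao and Nakamura~\cite{MN} found the
law of recurrence under Assumption~A, and their theorem is the starting point
of our argument. Ito and Tagawa~\cite{IT} recently treated space-time
singularities. Consequences for the trace and for the Weyl law appear in
\cite{Wu} and in Doll--Gannot--Wunsch~\cite{DGW}.

The inverse spectral problem is well understood on the line \cite{MT,CKK}. In
higher dimensions, the uniqueness theorems that we know of are semiclassical.
Datchev, Hezari and Ventura~\cite{DHV} determine radial monotone potentials,
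the harmonic one included, from the spectra of $-h^2\triangle+U$ as $h\to0$.
Guillemin, Uribe and Wang~\cite{GUW} use band invariants to determine classes
of small perturbations of the semiclassical oscillator. Such a family of
spectra gives the classical phase space volume at each finite energy. A single
spectrum does not, as Remark~\ref{rem:MT} illustrates. To our knowledge,
Theorems~\ref{thm:main} and~\ref{thm:borg} are the first results in dimension
$n\geq2$ that characterize $H_0$ at a fixed Planck constant in such classes.

We borrow several ideas. Separating the even and odd parts of a potential is
familiar from the work of Weinstein~\cite{We} and Guillemin~\cite{Gu} on
spheres. The improvement of decay in Lemma~\ref{lem:decay} follows the pattern
of Joshi--S\'a~Barreto~\cite{JS} and
Guillarmou--Mazzucchelli--Tzou~\cite{GMT}, who consider metrics with asymptotic
expansions. Theorem~\ref{thm:borg} combines the Gibbs variational principle
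with the Thomas--Reiche--Kuhn sum rule, whose use in spectral theory is
developed in Harrell--Stubbe~\cite{HaS}. Its plan resembles the Berger--Kazdan
proof of the Blaschke conjecture for spheres (see \cite{Be}).

Two cases remain open. For a metric that is not even, we do not know whether
one spectrum suffices; we obtain only the conditions in
Theorem~\ref{thm:sing}~(i). This is an analogue of the problem of maximally
degenerate Zoll Laplacians \cite{Ze2}. We also do not know whether
Theorem~\ref{thm:main}~(ii) holds for $n=2$.

Section~2 studies the geodesic flow and proves Theorem~\ref{thm:sing}.
Theorem~\ref{thm:main} is proved in Section~3. Section~4 contains the proof of
Theorem~\ref{thm:borg} and is independent of the other two.

\medskip
Our notation is as follows. We set $\jap{x}=(1+|x|^2)^{1/2}$, $D=-i\pa_x$ and
$\pi_1(x,\xi)=x$. The inner product and norm of $L^2(\R^n)$ are
$(\cdot,\cdot)$ and $\|\cdot\|$. The Hilbert--Schmidt norm is
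$\|\cdot\|_{\HS}$, and $\mathcal S$ is the Schwartz space. The eigenvalues of
an operator $A$, in increasing order and repeated according to multiplicity,
are $\lambda_i(A)$.

\section{Rigidity of the classical flow}

We use three standard facts of classical short-range scattering (see
\cite[Section~2]{Na} and \cite[Chapter~2]{DG}).

\begin{itemize}
\item[(F1)] The set $\T_\pm$ is open, and $S_\pm$ is a diffeomorphism of
$\T_\pm$ onto $\R^{2n}\setminus0$. It commutes with dilations of $\xi$, and
\[
k_0\circ S_\pm=k,\qquad S_\pm\circ\exp(tH_k)=\exp(tH_{k_0})\circ S_\pm .
\]
\item[(F2)] For $0<\varepsilon<1$ and $R_0$ large, the set
\[
\Omega_\pm=\bigl\{|x|\geq R_0,\ \tfrac12\leq|\xi|\leq2,\
\pm x\cdot\xi\geq-(1-\varepsilon)|x||\xi|\bigr\}
\]
lies in $\T_\pm$. On this set, both $S_\pm$ and $S_\pm^{-1}$ have the form
$(x+A,\xi+B)$ with
\[
|\pa_x^\alpha\pa_\xi^\beta A|\leq C_{\alpha\beta}|x|^{1-\mu-|\alpha|},\qquad
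|\pa_x^\alpha\pa_\xi^\beta B|\leq C_{\alpha\beta}|x|^{-\mu-|\alpha|}.
\]
After increasing $R_0$, the same is true of $\sigma$ on
$\Omega_+\cap\Omega_-$.
\item[(F3)] For $R_0$ large, every unit speed geodesic satisfies
$\frac{d^2}{dt^2}|x(t)|^2\geq1$ while $|x(t)|\geq R_0$.
\end{itemize}
We take $\varepsilon=\frac12$ unless otherwise stated. The theorem of Mao and
Nakamura \cite[Theorem~1.3]{MN} states that, for $u\in L^2(\R^n)$,
\begin{equation}\label{eq:MN}
\begin{aligned}
X\in\WF(e^{-i\pi H}u)&\iff S_+^{-1}\Gamma S_-X\in\WF(u)
&&\text{if }X\in\T_-,\\
X\in\WF(e^{i\pi H}u)&\iff S_-^{-1}\Gamma S_+X\in\WF(u)
&&\text{if }X\in\T_+.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:zoll}
If singularities recur for $H$, then $\T_+=\T_-=\R^{2n}\setminus0$ and
$(\Gamma\sigma)^2=\id$.
\end{lem}

\begin{proof}
Let $X\in\T:=\T_+\cap\T_-$, and put $X_1=S_+^{-1}\Gamma S_-X$ and
$X_2=S_-^{-1}\Gamma S_+X$. By hypothesis $e^{-i\pi H}u$ and $e^{i\pi H}u$ have
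the same wave front set. So by \eqref{eq:MN}, $X_1\in\WF(u)$ if and only if
$X_2\in\WF(u)$. Choose $u\in L^2$ whose wave front set is the ray through
$X_1$. Since $k(X_1)=k(X_2)$, we get $X_1=X_2\in\T$. For $Y=S_-X$ this means
that $\Gamma\sigma Y=S_-X_2$ lies in the domain of $\sigma$, and that
\begin{equation}\label{eq:inv}
\sigma\Gamma\sigma Y=S_+X_1=\Gamma Y .
\end{equation}

It remains to prove $\T=\R^{2n}\setminus0$. Let $q(y,\eta)=y\cdot\eta$. For
$Y=(y,\eta)$ in the domain of $\sigma$ with $|\eta|=1$, define the time delay
$\theta(Y)=q(Y)-q(\sigma Y)$. Since $q\circ\Gamma=q$, formula \eqref{eq:inv}
gives
\begin{equation}\label{eq:delay}
\theta(Y)+\theta(\Gamma\sigma Y)=0 .
\end{equation}
Let $\mathcal B$ be the open ball of radius $R_0+1$ about the origin, and let
$X(t)=\exp(tH_k)S_-^{-1}Y$. By (F1),
\[
q(S_-X(t))=q(Y)+t,\qquad q(S_+X(t))=q(\sigma Y)+t .
\]
If the geodesic meets $\mathcal B$, then by (F3) it lies in $\mathcal B$ during
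a single interval $(t_-,t_+)$. We have $X(t_\pm)\in\Omega_\pm$, and so
$q(S_\pm X(t_\pm))=O(1)$ by (F2). Hence $\theta(Y)=t_+-t_-+O(1)$. If the
geodesic misses $\mathcal B$, we apply (F2) at its point closest to the origin
and find $\theta(Y)=O(1)$. These bounds are uniform in $Y$.

Thus $\theta$ is bounded below, and by \eqref{eq:delay} it is bounded above. So
there is a constant $C$ such that every unit speed geodesic in $\T$ spends time
at most $C$ in $\mathcal B$. On the other hand, by (F3), a geodesic that is
trapped in one time direction eventually remains in $\{|x|\leq R_0\}$. All
nearby geodesics then spend time more than $C$ in $\mathcal B$. Hence $\T$ is
closed. It is also open and nonempty, and $\R^{2n}\setminus0$ is connected
because $n\geq2$.
\end{proof}

\begin{lem}\label{lem:trivial}
Under the hypotheses of Theorem~\ref{thm:sing}~(ii), we have $\sigma=\id$.
\end{lem}

\begin{proof}
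Suppose first that $g$ is even. Then $\sigma$ commutes with $\Gamma$, so
$\sigma^2=\id$ by Lemma~\ref{lem:zoll}. Consequently
\[
(\sigma-\id)(\sigma Y)-(\sigma-\id)(Y)=2(Y-\sigma Y).
\]
It follows that $\sigma Y=Y$ whenever $\|d\sigma-I\|\leq1$ on the segment from
$Y$ to $\sigma Y$, in some linear coordinates.

Let $\mathcal O$ be the interior of the fixed point set of $\sigma$. Take
orthonormal vectors $e_1,e_2$, and use the coordinates $(y/R,\eta)$. By (F2),
$\sigma$ tends to the identity in $C^1$ near $(e_1,e_2)$ as $R\to\infty$. Hence
$\mathcal O$ is nonempty. At a point $Y$ of the closure of $\mathcal O$ we have
$\sigma Y=Y$ and $d\sigma(Y)=I$, so $Y\in\mathcal O$ by the same criterion. By
connectedness, $\sigma=\id$.

Suppose next that singularities recur for $H+F\cdot x$. In the variable $x+F$,
this operator satisfies Assumption~A. Lemma~\ref{lem:zoll} shows that
$(\Gamma_F\sigma)^2=\id$, where $\Gamma_F(y,\eta)=(-y-2F,-\eta)$. Therefore
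\[
\Gamma\sigma\Gamma=\sigma^{-1}=\Gamma_F\sigma\Gamma_F,
\]
and $\sigma$ commutes with the translation
$\Gamma_F\Gamma(y,\eta)=(y-2F,\eta)$. So $(\sigma-\id)(y-2jF,\eta)$ does not
depend on $j\in\Z$. If $\eta$ is a unit vector not parallel to $F$, it tends to
zero as $j\to\infty$, by (F2) with a small $\varepsilon$. Homogeneity and
continuity give $\sigma=\id$.
\end{proof}

In the next two lemmas we assume $\T_\pm=\R^{2n}\setminus0$ and $\sigma=\id$.
Each geodesic is then asymptotic to one and the same parametrized line as
$t\to+\infty$ and as $t\to-\infty$.

\begin{lem}\label{lem:conj}
The metric $g$ has no conjugate points.
\end{lem}

\begin{proof}
Write $S=S_+=S_-$. A point $(x,\xi)$ with $k=\frac12$ and $|x|$ large lies in
$\Omega_+\cup\Omega_-$, and so $\pi_1S(x,\xi)=x+O(|x|^{1-\mu})$. The map $S$
takes a unit speed geodesic to a unit speed line. Hence every geodesic segment
between two points $x,x'$ far from the origin has length
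\[
|x-x'|+O(|x|^{1-\mu}+|x'|^{1-\mu}).
\]
Let $\gamma$ be a unit speed geodesic. We apply this formula to
$\gamma|_{[-L,L]}$ and to a minimizing segment with the same end points. It
gives
\[
2L-\operatorname{dist}_g(\gamma(-L),\gamma(L))\to0\qquad(L\to\infty).
\]
The left side is nonnegative and nondecreasing in $L$, so it vanishes. Thus
every geodesic minimizes distance between any two of its points.
\end{proof}

\begin{lem}\label{lem:decay}
If $n\geq3$, there is a diffeomorphism $\psi$ of $\R^n$ such that the
coefficients of $\psi^*g-g_0$ belong to $\mathcal S$.
\end{lem}

\begin{proof}
For $r$ large and $|\omega|=1$, put
$\psi(r\omega)=\pi_1S_+^{-1}(r\omega,\omega)$. By (F2), $\psi(x)-x$ is of class
$S^{1-\mu}$ near infinity. Cutting it off inside a large ball, we obtain an
admissible diffeomorphism. For large $r$, the curves $r\mapsto\psi(r\omega)$
are unit speed geodesics. By the Gauss lemma, $g(\pa_r\psi,\pa_\omega\psi)$ is
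independent of $r$. It is $O(r^{1-\mu})$, and therefore zero.

We replace $g$ by $\psi^*g$, which does not change the asymptotic lines of
geodesics. Then $f=g-g_0\in S^{-\mu}$, and
\begin{equation}\label{eq:gauge}
\sum_kf_{jk}(x)x_k=0\qquad\text{for large }|x|.
\end{equation}
It suffices to show that $f\in S^{-\nu}$ with $\nu>1$ implies
$f\in S^{-\nu-1/2}$.

We first estimate the integrals of $f$ over distant lines. Let $|\eta|=1$ and
$y\perp\eta$, with $b=|y|$ large. The geodesic asymptotic to $y+s\eta$ has the
form $\gamma(s)=y+s\eta+w(s)$, where $w$ is bounded uniformly in $(y,\eta)$,
and $w,\dot w\to0$ as $s\to\pm\infty$. The geodesic equation gives
$\ddot w=O((b+|s|)^{-\nu-1})$. Integrating from the nearer end, we obtain
\[
\dot w=O((b+|s|)^{-\nu}),\qquad w=O((b+|s|)^{1-\nu}).
\]
The identity $g(\dot\gamma,\dot\gamma)=1$ now reads
\[
2\eta\cdot\dot w(s)+f_{y+s\eta}(\eta,\eta)=O((b+|s|)^{-2\nu}).
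\]
Since $\int\dot w\,ds=0$, it follows that
\begin{equation}\label{eq:xray}
\int_\R f_{y+s\eta}(\eta,\eta)\,ds=O(b^{1-2\nu}).
\end{equation}

Next, for constant vectors $v,v'$, consider the linearized curvature
\[
K_f(v,v')=\pa_v^2f(v',v')-2\pa_v\pa_{v'}f(v,v')+\pa_{v'}^2f(v,v).
\]
It is a polynomial in $(v,v')$, and $K_f(v,v')/|v\wedge v'|^2$ depends only on
the span of $v$ and $v'$. Put $f^R(x)=R^\nu f(Rx)$. These tensors are bounded
in $S^{-\nu}$ on $\{|x|\geq\frac12\}$. Let $\Pi$ be an affine two-plane at
distance between $\frac12$ and $1$ from the origin. Let $K$ be the restriction
of $K_{f^R}(v,v')$ to $\Pi$, where $v,v'$ are orthonormal and parallel to
$\Pi$. Each derivative of $K$ is bounded in $L^1(\Pi)$, uniformly in $R$ and
$\Pi$. So $|\hat K(\zeta)|\leq C_N\jap{\zeta}^{-N}$ for all $N$.

Take any Cartesian coordinates $(s,p)$ on $\Pi$ centered at the point closest
to the origin. Then
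\[
\int K\,ds=\pa_p^2I(p),\qquad I(p)=\int f^R(\pa_s,\pa_s)\,ds .
\]
By \eqref{eq:xray}, $|I(p)|\leq CR^{-\nu}\jap{p}^{1-2\nu}$. This is integrable
in $p$, and hence $|\hat K(\zeta)|\leq CR^{-\nu}|\zeta|^2$. We split the
Fourier inversion integral at $|\zeta|=R^{(\nu-1)/4}$ and obtain
$\sup|K|\leq CR^{-1}$.

Let $|x|=1$. Since $n\geq3$, the planes through $x$ at distance more than
$\frac12$ from the origin form a nonempty open set. A polynomial of fixed
degree is controlled by its values on an open set. Hence all coefficients of
$K_{f^R}$ at $x$ are $O(R^{-1})$, uniformly in $x$ by rotation invariance. In
other words, $K_f=O(|x|^{-\nu-3})$.

Finally we differentiate \eqref{eq:gauge}. At the point $x=r\omega$, with
$\phi=f(v',v')$ and $v=x$ held constant, the three terms of $K_f(v,v')$ equal
$r^2\pa_r^2\phi$, $2(r\pa_r-1)\phi$ and $2\phi$. Therefore
\[
r\pa_r^2(r\phi)=K_f(x,v')=O(r^{-\nu-1}).
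\]
Both $r\phi$ and $\pa_r(r\phi)$ vanish at infinity, so two integrations give
$f=O(r^{-\nu-1})$. Interpolation with the bounds $f\in S^{-\nu}$ on dyadic
shells yields $f\in S^{-\nu-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
(i) Necessity is Lemma~\ref{lem:zoll}. Conversely, the stated conditions imply
that $S_+^{-1}\Gamma S_-$ is an involution of $\R^{2n}\setminus0$. Applying
\eqref{eq:MN} twice, we see that singularities recur.

(ii) By Lemmas~\ref{lem:zoll}--\ref{lem:conj}, $g$ has no conjugate points. For
$n=2$ we use the theorem of Bangert and Emmerich~\cite{BE}: a complete
Riemannian plane without conjugate points satisfies
\[
\liminf_{r\to\infty}\frac{\operatorname{Area}B(x,r)}{\pi r^2}\geq1,
\]
with equality only if it is flat. In our case equality holds because $g\to g_0$
at infinity.

For $n\geq3$ we use \cite[Theorem~1.1]{GMT}: a metric on $\R^n$ without
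conjugate points is isometric to $g_0$ if, near infinity, it differs from $g_0$
by $|x|^{-m}$ times a tensor whose coefficients are smooth in
$(1/|x|,x/|x|)\in[0,1]\times S^{n-1}$, for an integer $m>2$. This applies to
the metric $\psi^*g$ of Lemma~\ref{lem:decay}.

In both cases $g=\Psi^*g_0$ for some diffeomorphism $\Psi$. The components of
$\Psi$ have bounded gradient and zero Hessian with respect to $g$. The
Christoffel symbols of $g$ lie in $S^{-\mu-1}$, and so by induction
$\Psi''\in S^{-\mu-1}$. Thus $\Psi'$ has a limit along each ray. The limit does
not depend on the ray, since $n\geq2$ and $\Psi'$ varies by $O(r^{-\mu})$ on
the sphere of radius $r$. It is an orthogonal matrix, and after composing
$\Psi$ with its inverse we have $\Psi'-I\in S^{-\mu}$. As $\mu>1$, the same
reasoning shows that $\Psi(x)-x$ has a limit at infinity. After a translation,
$\Psi(x)-x\in S^{1-\mu}$.
\end{proof}

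\section{Proof of Theorem \ref{thm:main}}

Theorem~\ref{thm:sing} will reduce the problem to operators $H_0+W$ with a real
$W\in S^{2-\mu}$. For these operators the eigenfunctions belong to
$\mathcal S$, and the time evolution preserves $\mathcal S$. We treat the even
and odd parts of $W$ in turn.

\begin{lem}\label{lem:even}
Let $n\geq2$ and $W\in S^{2-\mu}$. If $H=H_0+W$ is periodic, then $W(x)+W(-x)$
is constant.
\end{lem}

\begin{proof}
Fix $y\in\R^n$ and a unit vector $\omega$, and let $R\to\infty$. For
$0\leq t\leq2\pi$ we set
\[
\varphi(x)=\pi^{-n/4}e^{iR\omega\cdot x-|x-y|^2/2},\qquad
u(t)=e^{-itH}\varphi,\qquad z(t)=y\cos t+R\omega\sin t .
\]
We compare $u(t)$ with
\[
v(t)=\exp\Bigl(-i\int_0^tW(z(s))\,ds\Bigr)e^{-itH_0}\varphi .
\]
Recall that $|v(t,x)|^2=G(x-z(t))$, where $G(x)=\pi^{-n/2}e^{-|x|^2}$. By
Duhamel's formula,
\begin{equation}\label{eq:close}
\|u(t)-v(t)\|\leq\int_0^{2\pi}\|(W-W(z(s)))v(s)\|\,ds
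\leq C\int_0^{2\pi}\jap{z(s)}^{1-\mu}ds=o(1).
\end{equation}
The Heisenberg equations give, on $\mathcal S$,
\[
e^{itH}xe^{-itH}=x\cos t+D\sin t
-\int_0^t\sin(t-s)\,e^{isH}(\nabla W)e^{-isH}\,ds .
\]
Since $\nabla W$ is bounded, we obtain, uniformly in $R$,
\begin{equation}\label{eq:moment}
\|\jap{x-z(t)}u(t)\|+\|\jap{x-z(t)}v(t)\|\leq C .
\end{equation}

We also have
\[
|\nabla W(x)-\nabla W(z)|\leq C\jap{z}^{-\mu}\jap{x-z}^{\mu}.
\]
For $|x-z|\leq\jap{z}/2$ this follows from the bound on $W''$, and otherwise
from the boundedness of $\nabla W$. Now $u$ and $v$ are normalized and $\mu<2$.
Hence \eqref{eq:moment} and H\"older's inequality imply
\begin{align*}
|(u,(\nabla W)u)-(v,(\nabla W)v)|
&\leq C\jap{z}^{-\mu}\int\jap{x-z}^\mu(|u|+|v|)|u-v|\,dx\\
&\leq C\jap{z}^{-\mu}\|u-v\|^{1-\mu/2}.
\end{align*}
Because $\mu>1$, we have $\int_0^{2\pi}\jap{z(t)}^{-\mu}dt=O(R^{-1})$. By
\eqref{eq:close}, the time integral of the last expression is $o(R^{-1})$.

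The expectation $m(t)=(u(t),xu(t))$ is $2\pi$-periodic by hypothesis, and it
solves $\ddot m+m=-(u,(\nabla W)u)$. So the integral of
$e^{it}(u,(\nabla W)u)$ over a period vanishes. We replace $u$ by $v$ and use
$z(t+\pi)=-z(t)$. With $Q=G*(W+W(-\,\cdot))$, the result is
\[
R\int_{-\pi/2}^{\pi/2}e^{it}\,\nabla Q(y\cos t+R\omega\sin t)\,dt\to0 .
\]
Subtract this from the same relation at $y+h$, and substitute $t=s/R$. The
integrand of the difference is $O(\jap{s}^{-\mu})$, uniformly in $R$. By
dominated convergence,
\[
\int_\R\Phi(y+s\omega)\,ds=0,\qquad
\Phi:=\nabla Q(\,\cdot+h)-\nabla Q\in S^{-\mu}.
\]

This holds for all $y$ and $\omega$. The derivatives of $\Phi$ of order $n$ are
integrable and also have zero integral over every line. Since $n\geq2$, each
frequency is orthogonal to some $\omega$, so their Fourier transforms vanish.
Thus $\Phi$ is a polynomial, and hence zero. As $h$ is arbitrary and
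$\nabla Q\to0$ at infinity, $Q$ is constant. The Fourier transform of $G$ has
no zeros, and the assertion follows.
\end{proof}

\begin{lem}\label{lem:odd}
If $W\in S^{2-\mu}$ is real and odd, then
$\lambda_i(H_0+W)-\lambda_i(H_0)\to0$ as $i\to\infty$.
\end{lem}

\begin{proof}
Let $W_t=e^{itH_0}We^{-itH_0}$. Its Weyl symbol is $W(x\cos t+\xi\sin t)$, and
$W_\pi=-W$. Hence, on $\mathcal S$,
\[
i[H_0,A]=W,\qquad\text{where }A=-\frac12\int_0^\pi W_t\,dt .
\]
Let $0\leq s\leq1$, and let $f$ be a normalized eigenfunction of $H_0+sW$. Then
$(f,[H_0+sW,A]f)=0$, and therefore
\begin{equation}\label{eq:virial}
|(f,Wf)|\leq\frac12\int_0^\pi|(f,[W,W_t]f)|\,dt .
\end{equation}

We use the Weyl calculus in $S(1,dx^2+d\xi^2)$
\cite[Sections~18.4--18.6]{Ho}. The symbol of $[W,W_t]$ is a bilinear
expression in the gradients of the two symbols. This expression commutes with
translations, and on bounded sets it is continuous for local $C^\infty$
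convergence. The gradients are bounded in $S(1,dx^2+d\xi^2)$, so $[W,W_t]$ is
bounded uniformly in $t$.

Now let $0<t<\pi$. Along any sequence $(x,\xi)\to\infty$, one of $x$ and
$x\cos t+\xi\sin t$ tends to infinity on a subsequence. The corresponding
translated gradient tends to zero locally in $C^\infty$. Thus the symbol of
$[W,W_t]$ vanishes at infinity with all its derivatives, and $[W,W_t]$ is
compact.

Normalized eigenfunctions of $H_0+sW$ tend weakly to zero as the eigenvalue
tends to infinity, uniformly in $s$. By dominated convergence, the right side
of \eqref{eq:virial} then tends to zero, uniformly in $s$. Finally, by analytic
perturbation theory, $\lambda_i(H_0+sW)$ is continuous and piecewise analytic
in $s$, with derivative $(f,Wf)$ for a corresponding normalized eigenfunction
$f$. We conclude by integrating over $0\leq s\leq1$.
\end{proof}

\begin{lem}\label{lem:heat}
If $W\in S^{2-\mu}$ is real and odd, then
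\[
\liminf_{\beta\downarrow0}\beta^{n/2-2}
\bigl(\Tr e^{-\beta(H_0+W)}-\Tr e^{-\beta H_0}\bigr)
\geq\frac1{2(2\pi)^{n/2}}\int W^2dx .
\]
\end{lem}

\begin{proof}
Let $b(\tau)$, $0\leq\tau\leq1$, be the standard Brownian bridge in $\R^n$, and
put $\gamma(\tau)=x+\sqrt\beta\,b(\tau)$. We express both traces by the
Feynman--Kac formula and average over the symmetry $(x,b)\mapsto(-x,-b)$. Their
difference equals
\[
(2\pi\beta)^{-n/2}\int_{\R^n}\mathbb E\Bigl[
e^{-\frac\beta2\int_0^1|\gamma|^2d\tau}
\Bigl(\cosh\Bigl(\beta\int_0^1W(\gamma)\,d\tau\Bigr)-1\Bigr)\Bigr]dx .
\]
The integrand is nonnegative. After division by $\beta^2$ it converges
pointwise to $W(x)^2/2$, and Fatou's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both (i) and (ii), $H$ is periodic. Theorem~\ref{thm:sing}~(ii) gives an
admissible $\Psi$ with $g=\Psi^*g_0$. With $J=|\det\Psi'|$, we have
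\[
T_\Psi\triangle T_\Psi^{-1}=\sum_{j,k}\pa_ja_{jk}\pa_k
-J^{-1/2}\sum_{j,k}\pa_j\bigl(a_{jk}\pa_kJ^{1/2}\bigr),
\]
and the last term is a function in $S^{-\mu-2}$. Moreover
$|\Psi^{-1}(x)|^2-|x|^2\in S^{2-\mu}$. Hence $T_\Psi^{-1}HT_\Psi-H_0$ is a real
potential in $S^{2-\mu}$. By Lemma~\ref{lem:even},
\[
T_\Psi^{-1}HT_\Psi=H_0+W+c
\]
with $W$ odd and $c$ constant.

In case (i), $\lambda_i(H_0+W)-\lambda_i(H_0)=-c$ for all $i$, so $c=0$ by
Lemma~\ref{lem:odd}. The two traces in Lemma~\ref{lem:heat} are then equal, and
$W=0$.

In case (ii), the numbers $\lambda_i(H_0+W)-\lambda_i(H_0)$ lie in a fixed
translate of $\Z$. By Lemma~\ref{lem:odd}, all but finitely many of them
vanish. The difference of the two traces is therefore $O(\beta)$. For $n\geq3$
we have $\beta^{n/2-1}\to0$, and Lemma~\ref{lem:heat} again gives $W=0$.

If $a_{jk}=\delta_{jk}$, then $\Psi$ is an admissible Euclidean isometry, so
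$\Psi=\id$. This proves the last statement.
\end{proof}

\section{Potentials with no prescribed asymptotics}

We now prove Theorem~\ref{thm:borg}. In this section $H=-\frac12\triangle+U$
satisfies its hypotheses. The Gibbs states of $H$ and $H_0$ have the same
entropy, because the spectra agree. We shall show that at high temperature the
Gibbs state of $H$ has almost the least expectation of $H_0$ that this entropy
allows. It must then be very close to the Gibbs state of $H_0$.

Since the spectrum is discrete and $U$ is bounded below, the eigenfunctions
decay exponentially \cite{Ag}. By elliptic regularity and the polynomial bounds
on the derivatives of $U$, they belong to $\mathcal S$. From $[H,x_a]=-iD_a$ we
get
\begin{equation}\label{eq:xp}
(l-j)P_lx_aP_j=-iP_lD_aP_j .
\end{equation}
We define
\[
t_{jl}=\sum_{a=1}^n\|P_lx_aP_j\|_{\HS}^2 .
\]
Then $t_{jl}=t_{lj}$, and $t_{jj}=0$ by \eqref{eq:dipole}. Taking the trace of
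$[x_a,[H,x_a]]=1$ over the range of $P_j$ gives the sum rule
\begin{equation}\label{eq:TRK}
\sum_l(l-j)\,t_{jl}=\frac n2\,d_j .
\end{equation}
The first lemma shows that transitions with $|l-j|$ as large as $j$ are
negligible.

\begin{lem}\label{lem:tail}
For every integer $N\geq1$,
\[
\sum_l(l-j)^{2N}t_{jl}\leq C_N\,d_j\,(1+j)^{2+(1+2\kappa)N}.
\]
\end{lem}

\begin{proof}
Let $H_*=H-\inf U+1$. If $f$ is a finite sum of eigenfunctions, then
\eqref{eq:dipole} and \eqref{eq:xp} give
\[
x_af=\frac1{2\pi}\int_0^{2\pi}(t-\pi)\,e^{itH}D_ae^{-itH}f\,dt .
\]
Hence $\|x_af\|\leq C\|H_*^{1/2}f\|$, and this extends to the form domain. It
follows that
\begin{equation}\label{eq:form}
\|Df\|^2+\|\Lambda^{1/2}f\|^2\leq C(f,H_*f),\qquad f\in\mathcal S .
\end{equation}

For $s\geq0$, let $\mathcal D^s$ be the span of the operators $c(x)D^\alpha$
such that $|\alpha|\leq2s$ and
$|\pa^\gamma c|\leq C_\gamma\Lambda^{s-|\alpha|/2+\kappa|\gamma|}$ for all
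$\gamma$. The commutator $[H,cD^\alpha]$ is a linear combination of
\[
(\pa_ac)D_aD^\alpha,\qquad(\triangle c)D^\alpha,\qquad
c\,(\pa^\gamma U)D^{\alpha-\gamma}\quad(0\neq\gamma\leq\alpha).
\]
Since $\kappa<\frac12$, inspection of these terms shows that
\begin{equation}\label{eq:comm}
[H,\mathcal D^s]\subset\Lambda^\kappa\mathcal D^{s+1/2}
\subset\mathcal D^{s+1/2+\kappa}.
\end{equation}

For $s=0,\frac12,1,\dots$, put
$\|f\|_s^2=\sum_{|\alpha|\leq2s}\|\Lambda^{s-|\alpha|/2}D^\alpha f\|^2$. We
claim that
\begin{equation}\label{eq:sob}
\|f\|_s\leq C_s(1+j)^s\|f\|\qquad\text{if }Hf=E_jf .
\end{equation}
Let $A=\Lambda^{s-|\alpha|/2}D^\alpha\in\mathcal D^s$. We apply \eqref{eq:form}
to $Af$, write $H_*A=AH_*+[H,A]$, and use \eqref{eq:comm}. This yields
\[
\|DAf\|^2+\|\Lambda^{1/2}Af\|^2
\leq C(1+j)\|Af\|^2+C\|\Lambda^\kappa Af\|\,\|f\|_{s+1/2}.
\]
The sum of the left sides over $|\alpha|\leq2s$ is at least $\|f\|_{s+1/2}^2$.
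Also, for any $\varepsilon>0$,
\[
\|\Lambda^\kappa Af\|\leq\varepsilon\|f\|_{s+1/2}+C_\varepsilon\|f\|_s .
\]
Hence $\|f\|_{s+1/2}^2\leq C(1+j)\|f\|_s^2$, and \eqref{eq:sob} follows by
induction.

Now $x_a\in\mathcal D^{1/2}$. By \eqref{eq:comm}, the $N$-fold commutator
$\operatorname{ad}_H^N(x_a)$ belongs to $\mathcal D^s$ for some
$s\in\frac12\Z$ with $s\leq1+(\frac12+\kappa)N$. If $Hf=E_jf$, then
\[
\sum_l(l-j)^{2N}\|P_lx_af\|^2=\|\operatorname{ad}_H^N(x_a)f\|^2
\leq C(1+j)^{2s}\|f\|^2 .
\]
We sum over $a$ and over an orthonormal basis of the range of $P_j$.
\end{proof}

For $0<\beta<1$, let
\[
Z=\sum_jd_je^{-\beta E_j}=\bigl(2\sinh(\beta/2)\bigr)^{-n},\qquad
r_j=Z^{-1}e^{-\beta E_j}.
\]
Then $\sum_jd_jr_j=1$ and $\sum_jd_jr_jE_j=\frac n2\coth(\beta/2)$. The
expectations of $H_0$ in the two Gibbs states differ by
\[
\mathcal E(\beta)=\sum_jr_j\Tr(P_jH_0P_j)-\frac n2\coth\frac\beta2 .
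\]

\begin{lem}\label{lem:upper}
For every $M$ we have $\mathcal E(\beta)\leq C_M\beta^M$.
\end{lem}

\begin{proof}
For $m\geq1$ put $b_m=\sum_jr_jt_{j,j+m}$. By symmetry,
$\sum_{j\geq m}r_jt_{j,j-m}=e^{-\beta m}b_m$. The sum rule \eqref{eq:TRK}
becomes
\[
\frac n2=\sum_{m\geq1}m(1-e^{-\beta m})\,b_m .
\]
By \eqref{eq:xp} and $t_{jj}=0$, we also have
\[
\sum_jr_j\Tr(P_jH_0P_j)=\frac12\sum_{j,l}r_j\bigl(1+(l-j)^2\bigr)t_{jl}
=\frac12\sum_{m\geq1}(1+m^2)(1+e^{-\beta m})\,b_m .
\]
All these sums converge absolutely by Lemma~\ref{lem:tail}. Combining the two
identities, we obtain
\[
\mathcal E(\beta)=\sum_{m\geq1}(1+e^{-\beta m})\,b_m
\biggl[\frac{1+m^2}2-m\,\frac{\tanh(\beta m/2)}{\tanh(\beta/2)}\biggr].
\]

The bracket vanishes for $m=1$. For $2\leq m\leq1/\beta$, the inequalities
$\tau-\tau^3/3\leq\tanh\tau\leq\tau$ show that it is at most
$\frac58m^2-\frac{11}{12}m^2$, which is negative. For all $m$ it is at most
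$m^2$. Hence, by Lemma~\ref{lem:tail},
\begin{align*}
\mathcal E(\beta)&\leq2\sum_{m>1/\beta}m^2b_m
\leq2\beta^{2N-2}\sum_mm^{2N}b_m\\
&\leq C_N\beta^{2N-2}\sum_jd_jr_j(1+j)^{2+(1+2\kappa)N}
\leq C_N'\beta^{(1-2\kappa)N-4}.
\end{align*}
As $\kappa<\frac12$ and $N$ is arbitrary, the lemma follows.
\end{proof}

The matching lower bound is a quantitative form of the Gibbs variational
principle.

\begin{lem}\label{lem:lower}
We have
$\|e^{-\beta H/2}-e^{-\beta H_0/2}\|_{\HS}^2\leq Z\beta\,\mathcal E(\beta)$.
\end{lem}

\begin{proof}
Let $P_l^0$ be the eigenprojections of $H_0$, and put
$c_{jl}=\Tr(P_jP_l^0)\geq0$. Then
\[
\sum_lc_{jl}=d_j,\qquad\sum_jc_{jl}=d_l,\qquad
\sum_lc_{jl}E_l=\Tr(P_jH_0P_j).
\]
Since $\log(r_j/r_l)=\beta(E_l-E_j)$, these relations give
\[
\beta\,\mathcal E(\beta)
=\sum_{j,l}c_{jl}\Bigl(r_j\log\frac{r_j}{r_l}-r_j+r_l\Bigr)
\geq\sum_{j,l}c_{jl}\bigl(\sqrt{r_j}-\sqrt{r_l}\bigr)^2 .
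\]
Here we used $\log\tau\leq\tau-1$ with $\tau=\sqrt{r_l/r_j}$. The last sum
equals $Z^{-1}\|e^{-\beta H/2}-e^{-\beta H_0/2}\|_{\HS}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:borg}]
Since $Z\leq\beta^{-n}$, Lemmas~\ref{lem:upper} and~\ref{lem:lower} imply
\[
\|e^{-\beta H/2}-e^{-\beta H_0/2}\|_{\HS}=O(\beta^2)\qquad(\beta\downarrow0).
\]
We apply this operator to $\varphi\in C_0^\infty(\R^n)$, divide by $\beta$, and
let $\beta\downarrow0$. We find $H\varphi=H_0\varphi$, and therefore
$U(x)=\frac12|x|^2$.

For the last statement, suppose $U$ is even and the two spectra agree with
those of $H_0$. Then the range of $P_j$ consists of functions of parity
$(-1)^j$. Multiplication by $x_a$ reverses parity, so \eqref{eq:dipole} holds.
\end{proof}

\end{document}
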